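\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage{hyperref}

\newtheorem{lma}{Lemma}[section]
\newtheorem{thm}[lma]{Theorem}
\newtheorem{cor}[lma]{Corollary}
\newtheorem{prop}[lma]{Proposition}
\newtheorem*{thm*}{Theorem}
\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\newtheorem{corintro}[thmintro]{Corollary}
\theoremstyle{definition}
\newtheorem{pbmintro}[thmintro]{Problem}
\newtheorem*{def*}{Definition}
\newtheorem{df}[lma]{Definition}
\newtheorem{nota}[lma]{Notation}
\newtheorem{constr}[lma]{Construction}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Rk}{\mathcal{R}}
\newcommand{\Var}{\operatorname{Var}}

\title[Amenability, ordinal ranks and orbit equivalence]{Amenability, ordinal ranks and orbit equivalence of minimal Cantor actions}
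\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Giordano, Matui, Putnam and Skau proved that every minimal action of $\Z^d$ on the Cantor set has the same orbits as a single homeomorphism. It has long been asked whether this holds for all countable amenable groups, as its measure-theoretic counterpart does.

We show that it does not. We construct a minimal, profinite action of a finitely generated amenable group on the Cantor set which is orbit equivalent neither to an action of $\Z$ nor to an AF relation. The action is essentially free, though not free. It is uniquely ergodic and almost finite, and its crossed product is classifiable.

The obstruction is an ordinal-valued rank. Ranks add up when the non-free directions of a product are made free one at a time, and an isoperimetric inequality lets us carry part of this gain over to graphs of bounded degree. Iterating the two steps exhausts all ordinals.
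\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

By the theorems of Dye \cite{Dye} and Ornstein--Weiss \cite{OW} (see also \cite{CFW}), any two ergodic measure-preserving actions of countable amenable groups on standard nonatomic probability spaces are orbit equivalent. The topological side of this theory was initiated by Giordano, Putnam and Skau. Here two actions on Cantor sets are \emph{orbit equivalent} if some homeomorphism maps the orbits of one onto the orbits of the other. The central results, obtained in \cite{GPS95,GPS04,GMPS08,GMPS10}, can be summarized as follows.

\begin{thm*}[Classification up to orbit equivalence]
Two minimal homeomorphisms of Cantor sets are orbit equivalent if and only if some homeomorphism identifies their sets of invariant probability measures. Every minimal AF relation on the Cantor set, and every minimal Cantor action of a finitely generated abelian group, is orbit equivalent to a minimal homeomorphism.
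\end{thm*}

Comparing the two theories leads to the following well-known question, which goes back to the work of Giordano, Putnam and Skau.

\begin{pbmintro}\label{pbm}
Is every minimal action of a countable amenable group on the Cantor set orbit equivalent to an action of $\Z$?
\end{pbmintro}

The measure-theoretic theorem makes no freeness assumption, and neither does Problem~\ref{pbm}. The question is also often asked for free actions only, and we comment on that version below. In both theories the main task is to exhaust the orbit relation by finite relations, so we isolate a weak form of this property.

\begin{def*}
An equivalence relation on a compact metrizable space $X$ is \emph{topologically hyperfinite} if it is contained in an increasing union $\bigcup_nE_n$, where each $E_n$ is an equivalence relation that is closed in $X\times X$ and has classes of bounded cardinality.
\end{def*}

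AF relations have this property, and it is invariant under orbit equivalence. There has been a fair amount of evidence that amenability should imply it. Gao and Jackson \cite{GJ}, building on work of Boykin and Jackson, constructed continuous embeddings of shift actions of $\Z^d$ into the tail equivalence relation, and proved that all Borel actions of countable abelian groups are hyperfinite in the Borel sense. The latter result was extended to polycyclic groups in \cite{CJMST}. For arbitrary amenable groups, the topological version of the Ornstein--Weiss tower theorem is Kerr's \emph{almost finiteness} \cite{Ker}. Glasner and Liu \cite{GL} have recently established it for all free actions on the Cantor set.

Non-free actions were taken up by Gardella, Geffen, Gesing, Kopsacheilis and Naryshkin \cite{GGGKN}. They study actions that are \emph{essentially free}, meaning that the fixed point set of each nontrivial group element is null for all invariant probability measures. They show that such fixed point sets do no harm to the theory of almost finiteness developed in \cite{KS}. For essentially free profinite actions, almost finiteness had been proved earlier by Ortega and Scarparo \cite{OS}.

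We show that Problem~\ref{pbm} has a negative answer, already within this well-behaved class.

\begin{thmintro}\label{thm:main}
There exist a two-generated amenable group $G$ and a minimal, profinite, essentially free action of $\Z\wr G$ on the Cantor set $X$ whose orbit relation
\begin{enumerate}
\item is not topologically hyperfinite, and
\item is not contained in the orbit relation of any free action of a countable group on $X$ by homeomorphisms.
\end{enumerate}
\end{thmintro}

\begin{corintro}\label{cor:main}
This action is not orbit equivalent to an action of $\Z$ or of any other countable abelian group, nor to an AF relation. Nevertheless, it is almost finite, its crossed product is classifiable, and it has the same invariant probability measures as a minimal homeomorphism of $X$.
\end{corintro}

Thus invariant measures do not classify minimal Cantor actions of amenable groups up to orbit equivalence. To our knowledge, no counterexample to Problem~\ref{pbm} was known. We stress that our proof uses points with nontrivial stabilizers. It does not decide Problem~\ref{pbm} for free actions, and it does not address Weiss' question on Borel hyperfiniteness.

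Our argument has a parallel in \cite[Section~5]{GGGKN}. There, Joseph's profinite actions of wreath products \cite{Jos} are handled by separating two kinds of directions: towers are built in a direction where the action is free, and are kept invariant in the non-free one. We use a similar separation to obstruct towers instead. On a finite orbit, any data attached to the points is automatically invariant in the directions that act trivially. If the data is semicontinuous, then the resulting upper bounds survive a small perturbation which makes one more direction free. We can therefore treat the directions of a product one after another.

In more detail, the Baire category theorem turns an exhaustion of the orbit relation into an ordinal-valued function, which must drop on a separating set whenever a finite orbit is perturbed to a much larger one. We call the resulting structure a \emph{ranking}. In Section~\ref{sec:prod} we show that if a class of finite graphs needs ordinals of size $\omega^\beta$, then its $D$-fold products need ordinals of size $\omega^\beta D$. These products have large degree. In Section~\ref{sec:degree} we replace them by graphs of degree at most three whose branch points are far apart, losing a factor much smaller than $D$. In Section~\ref{sec:action} we nest the two constructions so that no ordinal suffices. The distances between branch points are made to grow so fast that the resulting group is amenable.

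Several ingredients are borrowed. Section~\ref{sec:degree} combines the tensorization method of Bobkov and Houdr\'e \cite{BH}, the conductance argument of Lov\'asz and Simonovits \cite{LS}, and the replacement product of graphs (see \cite{HLW}). Placing generators far apart along a cycle goes back to B.~H.~Neumann and H.~Neumann \cite{NN}; see also \cite{BZ}. The use of distinct primes to build a profinite action of a wreath product follows Joseph \cite{Jos}.

\section{Preliminaries}

\subsection{Sparse graphs}
Set $\Pi=\langle t,f\mid f^2\rangle$, $S=\{t,t^{-1},f\}$ and $f_i=t^ift^{-i}$. Throughout, a \emph{graph} is a nonempty finite $\Pi$-set $V$, in which $v$ is adjacent to $sv$ for $s\in S$. We write $d$ for the path metric, which is infinite between different components. A \emph{map} of graphs is an equivariant map. A \emph{cycle} is a graph $\Z/n$ on which $t$ adds $1$ and $f$ acts trivially. The one-point cycle is denoted by $\ast$. All classes of graphs are assumed to contain $\ast$.

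For a class $\V$ of graphs, $\V^D$ denotes the class of products $V_1\times\dots\times V_D$ with $V_i\in\V$. Two points of a product are adjacent if in each coordinate they are equal or adjacent. A \emph{map} of products is a product of $D$ maps of graphs. A subset of a graph, or of a product, is \emph{$M$-scattered} if each of its connected subsets has at most $M$ points.

\begin{df}
A graph is \emph{$L$-sparse} if, for $0<|i|<L$, no point is moved by both $f$ and $f_i$.
\end{df}

\begin{lma}\label{lma:sparse}
Let $V$ be an $L$-sparse graph. If $0<|i-j|<L$, then $f_i$ and $f_j$ have disjoint supports in $V$, and hence commute on $V$. If $2R<L$, then every ball of radius $R$ has at most $4R+2$ points.
\end{lma}

\begin{proof}
The first claim follows by conjugation. By sparseness, a shortest path of length at most $R$ uses at most one $f$-edge. So every point of the ball around $v$ has the form $t^iv$ or $t^ift^jv$, where $|i|,|j|\le R$ and $t^jv$ is moved by $f$. There is at most one such $j$.
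\end{proof}

\subsection{Rankings}
In the following definition, the case $D=1$ gives rankings of $\V$ itself.

\begin{df}\label{df:ranking}
Let $\alpha$ be an ordinal. A \emph{ranking} of $\V^D$ of \emph{height} $\alpha$ is a collection $\Rk$ of pairs $(Y,\rho)$, where $Y\in\V^D$ and $\rho$ is a function from $Y$ to the ordinals $\le\alpha$, such that:
\begin{enumerate}[label=(\alph*)]
\item $(\ast,\alpha)\in\Rk$;
\item for each $(Y,\rho)\in\Rk$ there is $M\ge1$ with the following property. For every $Y'\in\V^D$ and every map $\pi\colon Y'\to Y$, there is $(Y',\rho')\in\Rk$ such that $\rho'\le\rho\circ\pi$ and the set $\{\rho'=\rho\circ\pi\}$ is $M$-scattered.
\end{enumerate}
We call $\rho'$ a \emph{response} to $\pi$.
\end{df}

Any collection of ordinal-valued pairs satisfying (a) and (b) becomes a ranking of height $\alpha$ once the pairs taking a value above $\alpha$ are discarded.

\subsection{Averaging ordinals}
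A \emph{random ordinal} is an ordinal-valued function on a finite probability space. For random ordinals $\xi$ on $W$ and $\xi'$ on $W'$, write $\xi'\preceq\xi$ if there is a measure-preserving map $\pi\colon W'\to W$ with $\xi'\le\xi\circ\pi$. Given $\kappa>0$, write $\xi'\prec_\kappa\xi$ if $\pi$ can be chosen so that moreover $\Prob(\xi'<\xi\circ\pi)\ge\kappa$. Let
\[
h_\kappa(\xi)=\sup\{h_\kappa(\xi')+1\colon \xi'\prec_\kappa\xi\}
\]
be the rank function of $\prec_\kappa$, with value $\infty$ outside the well-founded part. Since $\xi''\prec_\kappa\xi'\preceq\xi$ implies $\xi''\prec_\kappa\xi$, we have $h_\kappa(\xi')\le h_\kappa(\xi)$ whenever $\xi'\preceq\xi$. The next lemma shows that $\infty$ never occurs, so this inequality is strict when $\xi'\prec_\kappa\xi$.

\begin{lma}\label{lma:average}
Let $\beta$ be an ordinal, $N\in\N$ and $\kappa>0$. If $\xi<\omega^\beta N$ everywhere, then $h_\kappa(\xi)<\omega^\beta\lceil 2N/\kappa\rceil$. If $\xi<\omega^\beta$ everywhere, then $h_\kappa(\xi)<\omega^\beta$.
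\end{lma}

\begin{proof}
We use induction on $\beta$, for all $N$ and $\kappa$ at once. The second assertion is clear for $\beta=0$. For $\beta>0$ it follows from the first assertion for smaller exponents, because $\xi$ takes finitely many values.

For the first assertion, write $\xi=\omega^\beta c+\zeta$ with $c$ integer-valued and $\zeta<\omega^\beta$, and similarly for $\xi'$ and $\xi''$. It is enough to show, by induction on $k\ge0$, that
\begin{equation}\label{eq:avg}
\E c<k\kappa/2\quad\text{implies}\quad h_\kappa(\xi)<\omega^\beta k.
\end{equation}
This is vacuous for $k=0$. Assume it for $k$, and let $\E c<(k+1)\kappa/2$. Given $\xi'\preceq\xi$ together with a witness $\pi$, let $u'$ equal $\zeta'$ where $c'=c\circ\pi$, and $0$ elsewhere. By the second assertion, $h_{\kappa/2}(u')<\omega^\beta$. We claim that
\[
h_\kappa(\xi')\le\omega^\beta k+h_{\kappa/2}(u'),
\]
and prove this by induction on $h_{\kappa/2}(u')$.

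Let $\xi''\prec_\kappa\xi'$ with witness $\pi'$, and define $u''$ using $\pi\circ\pi'$. If $c''\ne c\circ\pi\circ\pi'$ with probability at least $\kappa/2$, then $\E c''<k\kappa/2$, and so $h_\kappa(\xi'')<\omega^\beta k$. Otherwise, $u''\le u'\circ\pi'$ with strict inequality on a set of probability at least $\kappa/2$. Hence
\[
h_\kappa(\xi'')\le\omega^\beta k+h_{\kappa/2}(u'')<\omega^\beta k+h_{\kappa/2}(u').
\]
The claim follows. Taking $\xi'=\xi$ gives \eqref{eq:avg} for $k+1$.
\end{proof}

\section{Rankings of products}\label{sec:prod}

The goal of this section is Theorem~\ref{thm:prod}. We enlarge the factors of a product one at a time, while the factors not yet treated remain points. One-point factors are omitted from the notation. We will use the following theorem of Gale \cite{Gale}, which is usually stated for cubes; the version for boxes follows by pulling back along monotone surjections.

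\begin{thm}[Hex theorem]\label{thm:hex}
If $\prod_{k=1}^D\{0,\dots,m_k\}$ is covered by sets $H_1,\dots,H_D$, then some $H_k$ contains a sequence of points, with consecutive terms at $\ell^\infty$-distance at most $1$, along which the $k$-th coordinate goes from $0$ to $m_k$.
\end{thm}

A \emph{walk} in a graph $V$ is a function $P\colon\{0,\dots,m\}\to V$ whose consecutive values are equal or adjacent. If $Y$ is a product, we say that $U\subseteq Y\times V$ \emph{crosses} $P$ if
\[
\{(y,i)\in Y\times\{0,\dots,m\}\colon (y,P(i))\in U\}
\]
has a connected subset meeting both $Y\times\{0\}$ and $Y\times\{m\}$. In this case $U$ has a connected subset whose projection to $V$ is exactly the range of $P$.

\begin{lma}\label{lma:onestep}
Let $\V$ be a class of graphs which contains all cycles and has no ranking of height less than $\omega^\beta$. Let $\Rk$ be a ranking of $\V^D$, and let $(Y,\rho)\in\Rk$, where $Y=V_1\times\dots\times V_{k-1}$ and $k\le D$. Let $A\subseteq Y$ and an integer $q\ge0$ satisfy $\rho<\omega^\beta(q+1)$ on $A$. Then there are $V\in\V$, a pair $(Y\times V,\sigma)\in\Rk$, and a walk in $V$ which is not crossed by
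\[
U_\sigma=\{(y,v)\in A\times V\colon\sigma(y,v)\ge\omega^\beta q\}.
\]
\end{lma}

\begin{proof}
Suppose first that $\beta=0$. Let $M$ be the constant of $(Y,\rho)$, let $V$ be a cycle with more than $M$ points, and let $\sigma$ be a response to $Y\times V\to Y$. On $U_\sigma$ we have $q\le\sigma(y,v)\le\rho(y)\le q$. So $U_\sigma$ is $M$-scattered, and it does not cross a walk that visits all of $V$.

Now let $\beta\ge1$, and suppose that the conclusion fails. Consider all pairs $(Y\times V,\sigma)\in\Rk$ satisfying $\sigma(y,v)\le\rho(y)$ everywhere. For such a pair and $v\in V$, define $u_v\colon Y\to\omega^\beta$ by
\[
u_v(y)=\begin{cases}\zeta+1&\text{if }(y,v)\in U_\sigma\text{ and }\sigma(y,v)=\omega^\beta q+\zeta,\\ 0&\text{if }(y,v)\notin U_\sigma.\end{cases}
\]
Give $Y$ the uniform measure and set $\bar\sigma(v)=h_{1/|Y|}(u_v)$. By Lemma~\ref{lma:average} we have $\bar\sigma<\omega^\beta$. The collection of pairs $(V,\bar\sigma)$ contains one with $V=\ast$, coming from $\rho$. To reach a contradiction, it suffices to verify condition~(b) of Definition~\ref{df:ranking}.

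Let $M$ be the constant of $(Y\times V,\sigma)$, let $\pi\colon V'\to V$ be a map, and let $\sigma'$ be a response to $\mathrm{id}\times\pi$. Then $u'_{v}\le u_{\pi(v)}$ for $v\in V'$, so $\bar\sigma'\le\bar\sigma\circ\pi$. If equality holds at $v$, then $u'_v=u_{\pi(v)}$. In that case $\sigma'$ agrees with $\sigma\circ(\mathrm{id}\times\pi)$ at all points of $U_{\sigma'}$ over $v$.

Let $C$ be a nonempty connected subset of $\{\bar\sigma'=\bar\sigma\circ\pi\}$, and choose a walk with range $C$. By assumption $U_{\sigma'}$ crosses it. Thus $C$ is the projection of a connected subset of $\{\sigma'=\sigma\circ(\mathrm{id}\times\pi)\}$, and so $|C|\le M$.
\end{proof}

\begin{thm}\label{thm:prod}
Let $\V$ be a class of graphs which contains all cycles and has no ranking of height less than $\omega^\beta$. Then $\V^D$ has no ranking of height less than $\omega^\beta D$.
\end{thm}

\begin{proof}
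Suppose that $\Rk$ is such a ranking. Start from the pair in Definition~\ref{df:ranking}(a) and from $A_0=\ast$. For $k=1,\dots,D$, apply Lemma~\ref{lma:onestep} with $A=A_{k-1}$ and $q=D-k$. This gives a pair $(V_1\times\dots\times V_k,\rho_k)\in\Rk$, a walk $P_k\colon\{0,\dots,m_k\}\to V_k$, and a set $U_k$ not crossing $P_k$, such that
\[
\rho_k<\omega^\beta(D-k)\quad\text{on}\quad A_k\coloneqq(A_{k-1}\times V_k)\setminus U_k.
\]
In particular $A_D$ is empty. Hence the sets
\[
H_k=\{(i_1,\dots,i_D)\colon(P_1(i_1),\dots,P_k(i_k))\in U_k\}
\]
cover $\prod_k\{0,\dots,m_k\}$. Theorem~\ref{thm:hex} now shows that some $U_k$ crosses $P_k$, a contradiction.
\end{proof}

\section{Isoperimetry and graphs of bounded degree}\label{sec:degree}

In this section we encode a product of $D$ graphs in a single sparse graph. Theorem~\ref{thm:transfer} shows that a ranking of the encodings gives a ranking of the products, at a cost of order $D^{5/6}$. It is essential that this cost is $o(D)$.

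\begin{nota}\label{nota:constants}
Given an integer $L\ge2$, set
\[
D=L^{12},\q\quad r=D^2,\qquad R=90\,r\sqrt D.
\]
We write $D(L)$ and $R(L)$ when $L$ varies. Throughout this section, $V,V_1,\dots,V_D$ are $(2R+1)$-sparse graphs, and $Y=V_1\times\dots\times V_D$. For $z,z'\in Y$, set $|z-z'|=\big(\sum_id(z_i,z_i')^2\big)^{1/2}$. The constants implicit in $O(\cdot)$ are absolute.
\end{nota}

For a function $u$ on $V$, let $\Delta u(z)=\sum_{s\in S}(u(z)-u(sz))$. For $v\in V$, set
\[
\mu_v=(1+R^2\Delta)^{-1}\delta_v.
\]
This is the law of the final position of a random walk from $v$ which, at each time, stops with probability $1/(1+3R^2)$ and otherwise applies a uniformly chosen element of $S$. It satisfies $\mu_v(z)=\mu_z(v)$, and $\pi_*\mu_v=\mu_{\pi(v)}$ for every map $\pi$. For the inner product
\[
Q(u,u')=\sum_zu(z)u'(z)+\frac{R^2}{2}\sum_{z\in V,\,s\in S}(u(z)-u(sz))(u'(z)-u'(sz)),
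\]
we have $Q(\mu_v,u)=u(v)$. For $y\in Y$, set $\mu_y=\mu_{y_1}\times\dots\times\mu_{y_D}$.

\begin{lma}\label{lma:harnack}
If $z,z'\in V$ are adjacent, then $\mu_z\le(1+30/R)\mu_{z'}$. Equivalently, $\mu_v(z)\le(1+30/R)\mu_v(z')$ for all $v\in V$.
\end{lma}

\begin{proof}
Let $\phi=(1-d(z,\cdot)/R)_+$. Lemma~\ref{lma:sparse} gives $Q(\phi,\phi)\le\frac52(4R+2)\le15R$. By the Cauchy--Schwarz inequality,
\[
1=Q(\mu_z,\phi)^2\le 15R\,Q(\mu_z,\mu_z)=15R\,\mu_z(z).
\]
Let $p$ be the probability that the walk from $z'$ visits $z$. By the Markov property, $\mu_{z'}\ge p\mu_z$ and $\mu_z(z')=\mu_{z'}(z)=p\mu_z(z)$. The same applies to every neighbour of $z$, so all terms on the left of
\[
\mu_z(z)+R^2\sum_{s\in S}(\mu_z(z)-\mu_z(sz))=1
\]
are nonnegative. Thus $R^2(1-p)\mu_z(z)\le1$, whence $p\ge1-15/R\ge(1+30/R)^{-1}$.
\end{proof}

For a real function $F$ on $V$, set $\partial F(z)=\max_{s\in S}(F(sz)-F(z))_+$. For a function $F$ on $Y$, let $\partial_iF$ denote this operation in the $i$-th variable, and set $|\nabla F|=\big(\sum_i(\partial_iF)^2\big)^{1/2}$. The proof of the next lemma follows the method of \cite{BH}.

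\begin{lma}\label{lma:iso}
For $y\in Y$ and $F\colon Y\to[0,1]$, we have
\[
\Var_{\mu_y}(F)\le1200R\,\E_{\mu_y}|\nabla F|.
\]
\end{lma}

\begin{proof}
First consider a single factor $V$, with the measure $\mu=\mu_v$. Set $a=|F-F(v)|$, $g=30R\,\partial F$ and $m=\min(g,g^2)$. Since $Q(\mu,a^2)=0$, Lemma~\ref{lma:harnack} gives
\begin{align*}
\E a^2&\le15R\sum_{z,s}\min(\mu(z),\mu(sz))\,|F(sz)-F(z)|\,(a(z)+a(sz))\\
&\le\sum_{z,s}\min(\mu(z),\mu(sz))\,g(z)\,(a(z)+a(sz)).
\end{align*}
At the second step we used the symmetry $(z,s)\leftrightarrow(sz,s^{-1})$ to keep only the pairs with $F(sz)>F(z)$. For $0\le b\le1$ one has $bg\le b^2/12+3m$. Therefore $\E a^2\le\frac12\E a^2+18\,\E m$, and so $\Var(F)\le36\,\E m$.

Let $I(p)=p(1-p)$ and $K=1200R$. As $0\le I(F)\le\frac14$ and $m,m^2\le g^2$, we have $(I(F)+36m)^2\le I(F)^2+(40g)^2$. Hence
\begin{equation}\label{eq:onedim}
I(\E F)=\E I(F)+\Var(F)\le\E\sqrt{I(F)^2+K^2(\partial F)^2}.
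\end{equation}

We claim that \eqref{eq:onedim} holds on products, with $|\nabla F|$ in place of $\partial F$. We use induction on the number of factors. Let $\E'$ be the expectation in all variables except the first, and set $\bar F=\E'F$. Then
\[
I(\bar F)\le\E'\Big(I(F)^2+K^2\sum_{i\ge2}(\partial_iF)^2\Big)^{1/2}\quad\text{and}\quad\partial\bar F\le\E'\partial_1F.
\]
Applying \eqref{eq:onedim} to $\bar F$, and then the triangle inequality in $\mathbb R^2$, proves the claim. It follows that $\Var(F)=I(\E F)-\E I(F)\le K\,\E|\nabla F|$.
\end{proof}

Next we define a random step on $Y$, using a piecewise linear cutoff as in \cite[Lemma~5.1]{GGGKN}. Let $\psi(j)=(r-|j|)_+$. Consider the random element
\[
\ell\,t^j\in\Pi,\qquad\ell=f_{-r}^{e_{-r}}\cdots f_r^{e_r},
\]
where the $e_i\in\{0,1\}$ are uniform, $j\in\Z$ has law proportional to $\psi^2$, and all choices are independent. The probabilities involved are rational. We can therefore fix a finite set $T$ and elements $g_\tau\in\Pi^D$, for $\tau\in T$, such that for uniformly distributed $\tau$ the coordinates of $g_\tau$ are independent copies of $\ell\,t^j$. By repeating each element equally often, we may assume that $2|T|$ is a square. For $z\in Y$, let $\nu_z$ be the law of $g_\tau z$.

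\begin{lma}\label{lma:step}
Let $A\subseteq Y$.
\begin{enumerate}
\item If $|z-z'|<r/4$, then $|\nu_z(A)-\nu_{z'}(A)|<1/2$.
\item For all $y\in Y$ and $\tau\in T$, we have $\mu_y(g_\tau^{-1}A)\le e^{11}\mu_y(A)^{3/4}$.
\end{enumerate}
\end{lma}

\begin{proof}
(1) For $v\in V$, let $\nu_v$ be the law of $\ell\,t^jv$. The involutions $f_{-r},\dots,f_r$ commute on $V$, and $\ell\,t^jf=\ell f_jt^j$, so $\nu_{fv}=\nu_v$. The Hellinger distance does not increase under pushforward, so
\[
\|\sqrt{\nu_{tv}}-\sqrt{\nu_v}\|_2^2\le\frac{\sum_j(\psi(j)-\psi(j-1))^2}{\sum_j\psi(j)^2}\le\frac3{r^2}.
\]
Hence $\|\sqrt{\nu_v}-\sqrt{\nu_{v'}}\|_2\le\sqrt3\,d(v,v')/r$. The squared Hellinger distance is subadditive under products, and therefore
\[
|\nu_z(A)-\nu_{z'}(A)|\le\|\sqrt{\nu_z}-\sqrt{\nu_{z'}}\|_2\le\sqrt3\,|z-z'|/r<1/2.
\]

(2) By Lemma~\ref{lma:sparse}, $\ell$ acts on any given point either trivially or as a single $f_i$. So each coordinate $g_i$ of $g_\tau$ moves points of $V_i$ by at most $3r$. On the component of $y_i$, which is the support of $\mu_{y_i}$, write $\mu_{y_i}(g_i^{-1}z)=(1+x_i(z))\mu_{y_i}(z)$. Then $\E x_i=0$, and Lemma~\ref{lma:harnack} gives $|x_i|\le e^{90r/R}-1\le2/\sqrt D$. Thus $\E(1+x_i)^4\le1+44/D$. By H\"older's inequality,
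\[
\mu_y(g_\tau^{-1}A)=\E_{\mu_y}\Big(1_A\prod_i(1+x_i)\Big)\le\mu_y(A)^{3/4}(1+44/D)^{D/4}.\qedhere
\]
\end{proof}

We now describe the encoding. The Margulis expanders \cite[Section~8]{HLW} provide an absolute constant $c>0$ and, on every set of square cardinality, a simple graph (in the usual sense) of degree at most $8$ with the following property: each set $A$ containing at most half of the vertices has at least $c|A|$ neighbours outside $A$.

\begin{constr}\label{con:Phi}
Fix such an expander on $\Omega=T\times\{0,1\}$. By Vizing's theorem its edges split into nine matchings, which we regard as involutions $a_1,\dots,a_9$ of $\Omega$. Let them act on the second factor of $Y\times\Omega$. Define one more involution of $Y\times\Omega$ by
\[
a_0(z,\tau,0)=(g_\tau z,\tau,1),\qquad a_0(z,\tau,1)=(g_\tau^{-1}z,\tau,0).
\]
Set
\[
\Phi_L(Y)=(Y\times\Omega)\times\Z/10L.
\]
Let $t$ add $1$ in the last coordinate. Let $f(x,iL)=(a_ix,iL)$ for $0\le i\le9$, and let $f$ fix all other points. Then $\Phi_L(Y)$ is an $L$-sparse graph.

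All choices depend only on $L$, so a map $\pi\colon Y'\to Y$ induces a map $\Phi_L(\pi)=\pi\times\mathrm{id}$. For $y\in Y$, let $\tilde\mu_y$ be the product of $\mu_y$ and the uniform measure on $\Omega\times\Z/10L$. Then $\Phi_L(\pi)_*\tilde\mu_{y}=\tilde\mu_{\pi(y)}$ for $y\in Y'$.
\end{constr}

\begin{prop}\label{prop:scattered}
There is an absolute constant $L_0\ge2$ such that the following holds for all $L\ge L_0$ and $M\ge1$. If $B\subseteq\Phi_L(Y)$ has $M$-scattered complement, then
\[
Y_B=\{y\in Y\colon\tilde\mu_y(B)<L^{-10}\}
\]
is $2M$-scattered.
\end{prop}

\begin{proof}
Call $x\in Y\times\Omega$ \emph{intact} if the circle $\{x\}\times\Z/10L$ misses $B$. If $x$ and $a_ix$ are intact, then their circles lie in the same component of $\Phi_L(Y)\setminus B$. For $z\in Y$, let $B_z\subseteq\Omega$ be the set of points over $z$ that are not intact. Let $\Theta_z$ be a largest component of $\Omega\setminus B_z$ in the expander, with $\Theta_z=\emptyset$ if $B_z=\Omega$. Every other component contains at most half of $\Omega$, and its outside neighbours belong to $B_z$. Hence
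\begin{equation}\label{eq:giant}
|\Omega\setminus\Theta_z|\le(1+8/c)|B_z|.
\end{equation}
Write $z\sim z'$ if $z=z'$, or if $\Theta_z$ and $\Theta_{z'}$ are nonempty and their circles lie in the same component of $\Phi_L(Y)\setminus B$. This is an equivalence relation on $Y$ whose classes have at most $M$ points. Moreover,
\begin{equation}\label{eq:link}
(\tau,0)\in\Theta_z\ \text{ and }\ (\tau,1)\in\Theta_{g_\tau z}\quad\text{imply}\quad z\sim g_\tau z.
\end{equation}

Fix $y\in Y_B$. We claim that, if $L$ is large enough, then some class has $\mu_y$-measure greater than $3/4$.

Let $z$ have law $\mu_y$, and let $\tau\in T$ be uniform and independent of $z$. We have $\E|B_z|/|\Omega|\le10L\,\tilde\mu_y(B)<10L^{-9}$. By \eqref{eq:giant}, $\Prob((\tau,e)\notin\Theta_z)=O(L^{-9})$ for $e=0,1$. Applying Lemma~\ref{lma:step}(2) for each fixed $\tau$, and then Jensen's inequality, we get
\[
\Prob\big((\tau,1)\notin\Theta_{g_\tau z}\big)\le e^{11}\,\Prob\big((\tau,1)\notin\Theta_z\big)^{3/4}=O(L^{-27/4}).
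\]
So by \eqref{eq:link},
\begin{equation}\label{eq:eta}
\eta\coloneqq\Prob(g_\tau z\not\sim z)=O(L^{-27/4}).
\end{equation}
Call $z\in Y$ \emph{good} if its class has $\nu_z$-measure greater than $3/4$. The points that are not good have total $\mu_y$-measure at most $4\eta$. By Lemma~\ref{lma:step}(1), good points $z\not\sim z'$ satisfy $|z-z'|\ge r/4$.

Suppose that the claim fails. Then some union $U$ of classes has $\mu_y(U)\in[\frac14,\frac34]$. Let $A$ be the set of good points of $U$, and define
\[
F(z)=\min\big(1,\ 16\,\mathrm{dist}(z,A)^2/r^2\big).
\]
This function is $0$ on $A$, and is $1$ at good points outside $U$. Thus, for large $L$,
\begin{equation}\label{eq:varlow}
\Var_{\mu_y}(F)\ge(1/4-4\eta)^2\ge1/25.
\end{equation}
If $F(z)=1$, then $|\nabla F|(z)=0$, since our gradient is one-sided. Otherwise, let $a\in A$ be nearest to $z$, so that $|z-a|<r/4$. Then $\partial_iF(z)\le16(2d(z_i,a_i)+1)/r^2$, and hence
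\[
|\nabla F|(z)\le16\big(2|z-a|+\sqrt D\big)/r^2.
\]
If moreover $z$ is good, then $z=a$. It follows that $\E_{\mu_y}|\nabla F|\le32\eta/r+16\sqrt D/r^2$. By Lemma~\ref{lma:iso} and \eqref{eq:eta},
\[
\Var_{\mu_y}(F)=O\big(\eta\sqrt D+D/r\big)=O(L^{-3/4}).
\]
This contradicts \eqref{eq:varlow} once $L$ exceeds an absolute constant, and the claim is proved.

For $y\in Y_B$, let $P_y$ be the class given by the claim. If $y,y'\in Y_B$ are adjacent, then Lemma~\ref{lma:harnack} gives $\mu_{y'}\ge e^{-30D/R}\mu_y\ge\frac12\mu_y$. Thus $\mu_{y'}(P_y)>1/4$, which forces $P_{y'}=P_y$. So on a connected set $C\subseteq Y_B$ the class $P_y$ is a constant $P$, and by symmetry
\[
\tfrac34|C|\le\sum_{y\in Y}\mu_y(P)=\sum_{z\in P}\mu_z(Y)=|P|\le M.\qedhere
\]
\end{proof}

\begin{thm}\label{thm:transfer}
Let $L\ge L_0$, and let $\V$ be a class of $(2R+1)$-sparse graphs. Let $\mathcal W$ be a class of graphs containing $\Phi_L(Y)$ for all $Y\in\V^D$. If $\mathcal W$ has a ranking of height less than $\omega^\beta N$, where $2N\le L^2$, then $\V^D$ has a ranking of height less than $\omega^\beta D$.
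\end{thm}

\begin{proof}
Let $\Rk$ be the given ranking, and set $\kappa=L^{-10}$. For $(\Phi_L(Y),\rho)\in\Rk$ and $y\in Y$, regard $\rho$ as a random ordinal on $(\Phi_L(Y),\tilde\mu_y)$, and let $\bar\rho(y)$ be the value of $h_\kappa$ on it. By Lemma~\ref{lma:average},
\[
\bar\rho<\omega^\beta\cdot2NL^{10}\le\omega^\beta D.
\]
A response to $\Phi_L(\ast)\to\ast$ shows that the collection of pairs $(Y,\bar\rho)$ contains one with $Y=\ast$.

It remains to verify Definition~\ref{df:ranking}(b). Let $M$ be the constant of $(\Phi_L(Y),\rho)$, let $\pi\colon Y'\to Y$ be a map, and let $\rho'$ be a response to $\Phi_L(\pi)$. Set $B=\{\rho'<\rho\circ\Phi_L(\pi)\}$. Since $\Phi_L(\pi)$ sends $\tilde\mu_y$ to $\tilde\mu_{\pi(y)}$, we have $\bar\rho'(y)\le\bar\rho(\pi(y))$ for all $y\in Y'$, with strict inequality whenever $\tilde\mu_y(B)\ge\kappa$. By Proposition~\ref{prop:scattered}, the set $\{\bar\rho'=\bar\rho\circ\pi\}$ is $2M$-scattered.
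\end{proof}

\section{A minimal action that is not topologically hyperfinite}\label{sec:action}

We first build a class of graphs with no ranking at all. We then show that its members can be made to be actions of a single amenable group, and finally we realize them as finite invariant sets inside a minimal system.

\begin{constr}\label{con:classes}
Let $L_0\le L_1<L_2<\cdots$ be integers with $L_{n+1}>2R(L_n)$ for $n\ge1$, and set $D_n=D(L_n)$. Let $\V_1,\V_2,\dots$ be the smallest classes of graphs such that each $\V_m$ contains all cycles, and
\[
\Phi_{L_n}(Y)\in\V_m\quad\text{whenever } n\ge m\text{ and }Y\in\V_{n+1}^{D_n}.
\]
Every member of $\V_m$ is a cycle or has this form. In particular it is $L_m$-sparse, and
\begin{equation}\label{eq:recursion}
\V_m=\V_{m+1}\cup\Phi_{L_m}\big(\V_{m+1}^{D_m}\big).
\end{equation}
Let $G$ be the quotient of $\Pi$ by the subgroup of elements that act trivially on all members of $\V_1$. This is a two-generated, residually finite group.
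\end{constr}

\begin{prop}\label{prop:noranking}
None of the classes $\V_m$ has a ranking.
\end{prop}

\begin{proof}
We show, by induction on $\beta$, that no $\V_m$ has a ranking of height less than $\omega^\beta$. A ranking of height $0$ would make all cycles $M$-scattered for a single $M$, which settles the case $\beta=0$. The limit case is immediate.

Assume the statement for $\beta$, and suppose that $\V_m$ has a ranking of height less than $\omega^{\beta+1}$. Its height is less than $\omega^\beta N$ for some $N\in\N$. Choose $n\ge m$ with $L_n^2\ge2N$. By Theorem~\ref{thm:transfer}, $\V_{n+1}^{D_n}$ has a ranking of height less than $\omega^\beta D_n$. In view of the induction hypothesis for $\V_{n+1}$, this contradicts Theorem~\ref{thm:prod}.
\end{proof}

\begin{prop}\label{prop:amenable}
The sequence $(L_n)$ can be chosen so that $G$ is amenable.
\end{prop}

\begin{proof}
Construction~\ref{con:Phi} makes sense for arbitrary $\Pi$-sets $V_i$, including $\Pi$ itself. Write $\Sigma=\Phi_L(\ast)$, so that $\Phi_L(Y)=Y\times\Sigma$. The action has the form
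\[
w(z,x)=(\theta(w,x)z,wx),
\]
for a cocycle $\theta\colon\Pi\times\Sigma\to\Pi^D$ that does not depend on $Y$. For a normal subgroup $J$ of $\Pi$, define the normal subgroup
\[
\varphi_L(J)=\{w\in J\colon wx=x\text{ and }\theta(w,x)\in J^D\text{ for all }x\in\Sigma\}.
\]
The operation $\varphi_L$ has the following properties.
\begin{enumerate}[label=(\roman*)]
\item If $J$ acts trivially on $V_1,\dots,V_D$, then $\varphi_L(J)$ acts trivially on $\Phi_L(Y)$.
\item It preserves inclusions and increasing unions.
\item If $\Pi/J$ is amenable, then so is $\Pi/\varphi_L(J)$, since it embeds in
\[
\Pi/J\times\Big(\big((\Pi/J)^D\big)^\Sigma\rtimes\mathrm{Sym}(\Sigma)\Big).
\]
\end{enumerate}

Let $J_L$ be the normal closure of the commutators $[f,f_i]$ with $|i|<L$, and set $J_\infty=\bigcup_LJ_L$. Then $J_L$ acts trivially on $L$-sparse graphs, and $\Pi/J_\infty\cong(\Z/2)\wr\Z$ is amenable.

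Take $L_1=L_0$, and suppose that $L_1,\dots,L_n$ have been chosen. Set $\Psi_n=\varphi_{L_1}\circ\dots\circ\varphi_{L_n}$. By (iii), the group $\Pi/\Psi_n(J_\infty)$ has a finite subset $F$ with $|sF\triangle F|<|F|/n$ for $s\in S$. Let $\lambda_n$ be the uniform probability measure on a set of representatives of $F$ in $\Pi$. Only finitely many relations $sw=w'$ hold modulo $\Psi_n(J_\infty)$ between these representatives. By (ii), we can choose $L_{n+1}>2R(L_n)$ so that they all hold modulo $\Psi_n(J_{L_{n+1}})$. The image $\bar\lambda_n$ of $\lambda_n$ in any quotient of $\Pi/\Psi_n(J_{L_{n+1}})$ then satisfies $\|s\bar\lambda_n-\bar\lambda_n\|_1<1/n$ for $s\in S$.

Once the whole sequence is chosen, $J_{L_{n+1}}$ acts trivially on the members of $\V_{n+1}$. By \eqref{eq:recursion} and (i), $\Psi_n(J_{L_{n+1}})$ acts trivially on the members of $\V_1$. So $G$ is a quotient of $\Pi/\Psi_n(J_{L_{n+1}})$ for every $n$, and it is amenable by Reiter's criterion.
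\end{proof}

From now on, $G$ denotes the amenable group just obtained.

\begin{constr}\label{con:action}
Let $G_j$ be the intersection of all subgroups of $G$ of index at most $j$. These form a decreasing sequence of normal subgroups of finite index, with trivial intersection. Let $p_j$ be the $j$-th prime, and set
\[
A_j=(\Z/p_j)[G/G_j],\qquad X=\prod_{j\ge1}A_j.
\]
Then $X$ is a compact abelian group homeomorphic to the Cantor set, and $G$ acts on it by automorphisms. Let $a\mapsto\bar a$ be the natural $G$-equivariant homomorphism $\Z[G]\to X$. The group $\Gamma=\Z\wr G=\Z[G]\rtimes G$ is amenable and three-generated, and it acts on $X$ by
\[
(a,g)\cdot x=\bar a+gx.
\]
\end{constr}

\begin{lma}\label{lma:action}
The action $\Gamma\curvearrowright X$ is minimal, profinite, uniquely ergodic and essentially free.
\end{lma}

\begin{proof}
By the Chinese Remainder Theorem, $\Z[G]$ maps onto each $A_1\times\dots\times A_j$. So the action is an inverse limit of transitive actions on finite sets. In particular it is minimal, and Haar measure is its only invariant probability measure.

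Let $(a,g)$ be nontrivial. If $g=1$, then $\bar a\ne0$, and there are no fixed points. If $g\ne1$, then the fixed point set is empty or is a coset of $\prod_j\{x\in A_j\colon gx=x\}$. All but finitely many of these factors are proper subgroups, so this set is null.
\end{proof}

An \emph{embedding} of a finite $G$-set will mean a $G$-equivariant injection into $\bigoplus_jA_j\subseteq X$.

\begin{lma}\label{lma:perturb}
Let $\pi\colon V'\to V$ be an equivariant map of finite $G$-sets, and let $\iota$ be an embedding of $V$. Then $\iota\circ\pi$ is a pointwise limit of embeddings of $V'$.
\end{lma}

\begin{proof}
Write $V'=\bigsqcup_{i=1}^kG/H_i$. For large $j$, we have $p_j>k$ and $G_j\subseteq\bigcap_iH_i$, and the $j$-th coordinate of $\iota$ vanishes. Sending $gH_i$ to $i$ times the indicator function of $gH_i/G_j$ gives an equivariant injection $\iota_j\colon V'\to A_j$. The embeddings $\iota\circ\pi+\iota_j$ converge to $\iota\circ\pi$.
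\end{proof}

The next lemma is a standard consequence of the Baire category theorem.

\begin{lma}\label{lma:baire}
Let $\mathcal C$ be a countable cover of $X$ by closed sets. There is an ordinal-valued function $\rho$ on $X$ such that, for each $x\in X$, there are an open neighbourhood $U_x$ of $x$ and a set $C_x\in\mathcal C$ satisfying
\[
\rho\le\rho(x)\text{ on }U_x\quad\text{and}\quad\{x'\in U_x\colon\rho(x')=\rho(x)\}\subseteq C_x.
\]
\end{lma}

\begin{proof}
Set $X_0=X$. Obtain $X_{\alpha+1}$ from $X_\alpha$ by removing the relative interiors of the sets $X_\alpha\cap C$, for $C\in\mathcal C$, and take intersections at limit ordinals. By Baire's theorem these closed sets decrease strictly until they are empty. For $x\in X_\alpha\setminus X_{\alpha+1}$, put $\rho(x)=\alpha$, and choose $U_x$ and $C_x$ with $U_x\cap X_\alpha\subseteq C_x$. Then $U_x$ misses $X_{\alpha+1}$, as required.
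\end{proof}

Together with Lemma~\ref{lma:action}, the following proves Theorem~\ref{thm:main}.

\begin{thm}\label{thm:final}
The orbit relation of $G\curvearrowright X$ is not topologically hyperfinite, and it is not contained in the orbit relation of a free action of a countable group on $X$ by homeomorphisms. The same is therefore true for $\Gamma\curvearrowright X$.
\end{thm}

\begin{proof}
Suppose that one of the two assertions fails. In the first case, let $(E_n)$ witness topological hyperfiniteness, and let $\mathcal C$ consist of the sets
\[
\{x\in X\colon(x,tx)\in E_n\text{ and }(x,fx)\in E_n\},\qquad n\in\N.
\]
In the second case, let $H\curvearrowright X$ be the free action, and let $\mathcal C$ consist of the sets
\[
\{x\in X\colon tx=hx\text{ and }fx=h'x\},\qquad h,h'\in H.
\]
In both cases $\mathcal C$ is a countable closed cover of $X$. Take $\rho$, $U_x$ and $C_x$ from Lemma~\ref{lma:baire}. Consider the collection of all pairs $(V,\rho\circ\iota)$, where $V\in\V_1$ and $\iota$ is an embedding of $V$. It contains $(\ast,\rho(0))$. We will verify Definition~\ref{df:ranking}(b), in contradiction with Proposition~\ref{prop:noranking}.

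Fix $V$ and $\iota$, and let $\pi\colon V'\to V$ be a map with $V'\in\V_1$. By Lemma~\ref{lma:perturb}, there is an embedding $\iota'$ of $V'$ with $\iota'(v)\in U_{\iota\pi(v)}$ for all $v\in V'$. Then $\rho\circ\iota'\le\rho\circ\iota\circ\pi$. Let $P$ be a connected set on which equality holds. Then
\begin{equation}\label{eq:samepiece}
\iota'(v)\in C_{\iota\pi(v)}\quad\text{and}\quad\iota\pi(v)\in C_{\iota\pi(v)}\qquad\text{for all }v\in P.
\end{equation}
We must bound $|P|$ in terms of $(V,\iota)$ alone. Note that each edge of $P$ has the form $\{v,sv\}$ with $s\in\{t,f\}$.

In the first case, let $n$ bound the indices of the finitely many sets $C_x$ with $x\in\iota(V)$. By \eqref{eq:samepiece}, $\iota'$ sends the two ends of each edge of $P$ to $E_n$-related points. So $\iota'(P)$ lies in a single $E_n$-class. As $\iota'$ is injective, $|P|$ is at most the maximal size of such a class.

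In the second case, \eqref{eq:samepiece} gives, for any adjacent $v,w\in P$, an element $h\in H$ with
\[
h\iota'(v)=\iota'(w)\quad\text{and}\quad h\iota\pi(v)=\iota\pi(w).
\]
Multiplying along paths, we find such an $h$ for all $v,w\in P$. If $\pi(v)=\pi(w)$, then $h=1$ by freeness, and so $v=w$. Thus $|P|\le|V|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
An action that is orbit equivalent to $\Gamma\curvearrowright X$ is minimal. A minimal action of an abelian group is free modulo its kernel, because its fixed point sets are closed and invariant. An AF relation is an increasing union of compact \'etale equivalence relations, and these are closed and have classes of bounded size. Both possibilities are therefore excluded by Theorem~\ref{thm:final}.

The action is profinite, so it has comparison \cite[Lemma~2.4]{Jos}, and it has the small boundary property because $X$ is zero-dimensional. An essentially free action of an infinite amenable group with these two properties is almost finite \cite[Corollary~3.8]{GGGKN}; see also \cite{OS}. Being minimal and essentially free, the action is topologically free, and its crossed product is classifiable by \cite[Theorem~12.4]{Ker}, exactly as in the proof of \cite[Corollary~4.5]{GGGKN}. Finally, identifying each $A_j$ with $\{0,\dots,|A_j|-1\}$ turns $X$ into an adding machine. This is a minimal homeomorphism whose unique invariant probability measure is again Haar measure.
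\end{proof}

\end{document}
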